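\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{rem*}{Remark}

\def\cC{\mathcal{C}}\def\cI{\mathcal{I}}\def\cJ{\mathcal{J}}\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}
\def\fa{\mathfrak{a}}\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}
\def\bA{\mathbb{A}}\def\bC{\mathbb{C}}\def\bG{\mathbb{G}}\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}\def\bR{\mathbb{R}}\def\bT{\mathbb{T}}\def\bZ{\mathbb{Z}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
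\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Grad}{Grad}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dist}{dist}
\def\oST{\overline{\mathrm{ST}}}
\def\sm{\smallsetminus}
\newcommand{\lr}[1]{\langle{#1}\rangle}
\newcommand{\step}[1]{\par\vspace{0.5em}\noindent{\sc #1}}
\numberwithin{equation}{section}

\title{On numerical criteria for proper moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Proper moduli spaces are usually constructed by discarding the objects that have a filtration of a destabilizing type. In this article we prove that for a large class of smooth stacks every open substack with a proper good moduli space, projective or not, arises in this way. The class contains all smooth $S$-complete stacks, the stacks of parabolic $G$-bundles on curves, quotients of flag varieties by reductive groups and quotients of smooth proper varieties by tori. For smooth complex stacks that are $S$-complete and $\Theta$-reductive we also determine which sets of types occur. This classifies their proper moduli spaces. An example for $\PGL_2$ shows that the result fails for general quotient stacks.
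\end{abstract}

\maketitle

\section{Introduction}

Most moduli stacks have a proper moduli space only after one passes to an open substack. The valuative criteria of \cite{AHLH} decide whether a given open substack is suitable, but they do not say what the candidates are. Heinloth and Zhang \cite{HZ} ask for a description of all of them. They give one for quotients of smooth projective varieties by tori, by proving the moment measure conjecture of Bia\l ynicki-Birula and Sommese \cite{BBS87}. In this article we answer the question for every smooth complex stack that is $S$-complete and $\Theta$-reductive. This includes representations of quivers and linear actions of arbitrary reductive groups. The main step holds for many more stacks and in all characteristics: every proper moduli space is defined by a Hilbert--Mumford criterion, although in general not by a line bundle.

Complete quotients that do not come from GIT go back to \cite{BBS83}, and every non-projective complete toric variety is an example. Apart from torus actions, full classifications have been obtained for particular stacks, such as sheaves on a smooth curve \cite{FHWZ}, rank one sheaves on a nodal curve \cite{Viv} and Gorenstein curves of genus one \cite{BDLP}. For a general stack of finite type Zhang \cite{Z1} proved that there are only finitely many proper moduli spaces. He stratifies an atlas so that the closures of points form flat families, and he announces a classification in terms of these strata. In \cite{Z2} he proved Bia\l ynicki-Birula's conjecture that a complete quotient by a maximal torus, if invariant under the normalizer, induces a complete quotient by the reductive group. This constructs quotients, whereas our concern is to show that there are no others than the expected ones.

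To state the results, let $\cX$ be a smooth connected algebraic stack with affine diagonal. Following \cite{HL}, a \emph{filtration} of a point $x$ is a morphism $f\colon\Theta=[\bA^1/\bG_m]\to\cX$ with $f(1)=x$. Its \emph{type} is the connected component of the stack of filtrations in which it lies. For a quiver representation the type consists of the weights and dimension vectors of the graded pieces. For a linear action it is a conjugacy class of cocharacters. Let $\Lambda$ be the set of types. Inversion on $\bG_m$ defines an involution $\alpha\mapsto-\alpha$ of $\Lambda$. Let $Z_\alpha\subseteq|\cX|$ be the set of points that have a filtration of type $\alpha$. For a subset $D\subseteq\Lambda$ and an open substack $\cU\subseteq \cX$ put
$$\cX^{ss}(D):=|\cX|\sm\bigcup_{\alpha\in D}Z_\alpha,\qquad D(\cU):=\{\alpha\in\Lambda\mid Z_\alpha\cap\cU=\varnothing\}.$$
In GIT one takes for $D$ the types on which a line bundle has positive weight. Our first main result is the following.

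\begin{mthm}\label{thm:HM}
Let $G$ be a connected reductive group over an algebraically closed field and let $\cX$ be one of the following stacks:
\begin{enumerate}
\item[(a)] a smooth connected $S$-complete stack;
\item[(b)] a connected component of the stack of $G$-bundles on a smooth projective curve, with reductions to parabolic subgroups at finitely many points;
\item[(c)] a quotient $[X/G]$ of a smooth proper variety with globally generated tangent bundle;
\item[(d)] a quotient $[X/T]$ of any smooth proper variety by a torus.
\end{enumerate}
If a non-empty open substack $\cU\subseteq\cX$ has a proper good moduli space, then
$$\cU=\cX^{ss}(D(\cU)).$$
\end{mthm}

It remains to say which sets $D$ occur. For this we work over $\bC$. A connected component $\omega$ of $\Map(B\bG_m^2,\cX)$ defines types $\omega(a,b)\in\Lambda$ by restriction along $t\mapsto(t^a,t^b)$. Let $\gamma\in H^{2c}(\cX,\bQ)$ be the cycle class of the closure of a general point of $\cX$. We call $D\subseteq\Lambda$ a \emph{stability datum} if it satisfies two conditions.
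\begin{enumerate}
\item[(S)] If $\omega(1,0)\notin D$, $\omega(-1,0)\notin D$ and $\omega(0,1)\in D$, then $\omega(N,1)\in D$ for all $N\gg0$.
\item[(P)] There is a class $\mu\in H_{2c}(\cX,\bQ)$ with $\lr{\gamma,\mu}=1$ that lies in the image of $H_{2c}(\cX\sm\overline{Z}_\alpha,\bQ)$ for each $\alpha\in D$.
\end{enumerate}
In (P) each type imposes a linear condition on $\mu$ that does not depend on $D$. We call $D$ \emph{saturated} if it contains every $\alpha$ with $Z_\alpha\subseteq\bigcup_{\beta\in D}Z_\beta$.

\begin{mthm}\label{thm:class}
Let $\cX$ be a smooth connected stack over $\bC$ that is $S$-complete and $\Theta$-reductive. A non-empty quasi-compact open substack of $\cX$ has a proper good moduli space if and only if it equals $\cX^{ss}(D)$ for a stability datum $D$.

If $\cX$ is of finite type, then $D\mapsto\cX^{ss}(D)$ is a bijection from the saturated stability data to the non-empty open substacks with a proper good moduli space.
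\end{mthm}

For linear actions and finite stabilizers this becomes explicit. Let $V$ be a representation of a connected complex reductive group $G$. Let $T$ be a maximal torus, $W$ the Weyl group, $\Delta$ the product of the positive roots and $\chi_1,\dots,\chi_n$ the weights of $V$. The elements of $A:=(\Sym X^*(T)_\bQ)^W$ can be evaluated on cocharacters of $G$. For $\eta\in A$ homogeneous of odd degree, possibly zero, put
$$V^s(\eta):=\{v\in V\mid \eta(\lambda)<0\text{ for all cocharacters }\lambda\neq0\text{ such that }\lim_{t\to0}\lambda(t)v\text{ exists}\}.$$
Let $I(\eta)\subseteq A$ be the ideal spanned by the polynomials
$$\frac1\Delta\sum_{w\in W}\sgn(w)\,w\Big(f\prod_{\lr{\chi_i,\lambda}<0}\chi_i\Big),$$
where $f\in\Sym X^*(T)_\bQ$ and $0\ne\lambda\in X_*(T)$ satisfies $\eta(\lambda)\geq0$.

\begin{mthm}\label{thm:linear}
The non-empty invariant open subsets $U\subseteq V$ for which $[U/G]$ is a proper Deligne--Mumford stack are exactly the sets $V^s(\eta)$ for which $A/I(\eta)$ is non-zero in degree $\dim V-\dim G$. For these $H^*(U/G,\bQ)\cong A/I(\eta)$, with degrees doubled.
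\end{mthm}

\begin{rem*}
So all such quotients are obtained by replacing Mumford's character by an invariant polynomial of odd degree. For characters the description of the cohomology is due to Ellingsrud and Str\o mme \cite{ES}. A presentation of the Chow ring for quotients induced by free complete torus quotients is given in \cite{Z2}.
\end{rem*}

One might expect (c) and (d) to be special cases of a statement about all reductive group actions. This is not so.

\begin{mthm}\label{thm:example}
There are a smooth projective complex $\PGL_2$-variety $X$, an invariant open subset $U$ that is a principal bundle over a smooth projective surface, and points $z\notin U$ and $z'\in U$ that have filtrations of exactly the same types.
\end{mthm}

The strategy for Theorem \ref{thm:HM} is the following. A family with generic fiber in $\cU$ and special fiber $z\notin\cU$ has a second limit in $\cU$. As in \cite{Hei}, the two limits are joined by a chain of filtrations. We show that in cases (a)--(c) the chain can be chosen free, in a sense modeled on free rational curves \cite{KMM}. Its nodes can then be smoothed independently, which forces the first filtration of the chain to be destabilizing. In case (d) the chains need not be free, and we consider all families through $z$ at once. They form a contractible space of valuations, and the destabilizing cocharacter is found by a fixed point argument on a sphere. For Theorem \ref{thm:class} we take from \cite{HZ} the idea of using cycle classes of orbit closures. The class $\mu$ in (P) plays the role of their moment measure.

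\subsection*{Notation and conventions}
We work over an algebraically closed field $k$. The stack $\cX$ is always algebraic, locally of finite type over $k$ and has affine diagonal. Good moduli spaces \cite{Alp} are algebraic spaces. Over $\bC$ we use singular homology and cohomology with rational coefficients. A function $f$ on a variety with a torus action has weight $\chi$ if $f(tx)=\chi(t)f(x)$.

\section{Recollection on filtrations}

In this section we collect the results on good moduli spaces and on stacks of filtrations that will be used.

\subsection{The valuative criteria}
For a DVR $R$ with uniformizer $\pi$ let $\Theta_R=\Theta\times\Spec R$ and $\oST_R=[\Spec R[x,y]/(xy-\pi)\,/\,\bG_m]$, where $x$ and $y$ have weights $1$ and $-1$. Both stacks are regular and have a unique closed point $0$, which has codimension $2$. A stack is \emph{$\Theta$-reductive}, respectively \emph{$S$-complete}, if every morphism to it from $\Theta_R\sm0$, respectively from $\oST_R\sm0$, extends over $0$. Such extensions to $\cX$ are unique by Hartogs' lemma, because the diagonal of $\cX$ is affine.

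\begin{thm}[{\cite[Section 3, Theorems A and A.8]{AHLH}}]\label{thm:AHLH}
Let $\cU$ be a stack of finite type with affine diagonal.
\begin{enumerate}
\item If $\cU$ has a separated good moduli space, then it is $\Theta$-reductive and $S$-complete. The converse holds in characteristic $0$.
\item If $\cU$ has a proper good moduli space, then every point of $\cU$ over the fraction field of a DVR extends to the DVR after a finite field extension.
\end{enumerate}
\end{thm}

\subsection{Types of filtrations}
We use the following facts from \cite[Section 1]{HL}. The stacks $\Grad(\cX)=\Map(B\bG_m,\cX)$ and $\Filt(\cX)=\Map(\Theta,\cX)$ are algebraic and locally of finite type. Evaluation at $1$ is a representable separated morphism $\ev\colon\Filt(\cX)\to\cX$. Restriction to $0$ is a morphism $\gr\colon\Filt(\cX)\to\Grad(\cX)$ that is bijective on connected components. The functor $\Filt$ preserves smooth stacks and smooth morphisms.

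We write $\Filt_\alpha$ for the component of $\Filt(\cX)$ given by $\alpha\in\Lambda$. It is irreducible if $\cX$ is smooth. The set $\Lambda$ is the rank one part of the component lattice of \cite{BHIK}. It does not change if $k$ is enlarged. We also write $\gr f$ for the underlying point $f(0)$ of $\cX$. Since $\Theta$ maps to $B\bG_m$, the point $\gr f$ has filtrations of both types $\pm\alpha$ if $f$ has type $\alpha$.

\begin{example}\label{ex:types}
For a representation $V$ of a connected reductive group $G$ and $\cX=[V/G]$ we have $\Lambda=X_*(T)/W$. The set $Z_\lambda$ is given by $G\cdot V^{\lambda\geq0}$, where $V^{\lambda\ge0}$ is the sum of the weight spaces with $\lr{\chi,\lambda}\geq0$. This stack has an affine good moduli space, so it is $S$-complete and $\Theta$-reductive.

For a torus $T$ acting on a smooth proper variety $X$, a type for $[X/T]$ is a cocharacter $\lambda$ together with a component $F$ of $X^\lambda$. The set $Z_{(\lambda,F)}$ is given by the Bia\l ynicki-Birula cell $\{x\mid\lim_{t\to0}\lambda(t)x\in F\}$, which is smooth, irreducible and locally closed \cite{BB}.
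\end{example}

\subsection{Iterated filtrations}
An \emph{iterated filtration} of $x$ consists of a filtration $f$ of $x$ and a morphism $g\colon B\bG_m\times\Theta\to\cX$ whose restriction to $B\bG_m\times1$ is $\gr f$. Its type is the component $\omega$ of $\Map(B\bG_m^2,\cX)$ containing $g|_{B\bG_m\times0}$. Then $f$ has type $\omega(1,0)$, and $g$ gives a filtration of type $\omega(0,1)$ of the point $\gr f$. The following lemma is a form of the perturbation of filtrations in \cite{HL}.

\begin{lem}\label{lem:perturb}
Let $\cX$ be smooth and $\operatorname{char}k=0$.
\begin{enumerate}
\item If $x$ has an iterated filtration of type $\omega$, then $x\in Z_{\omega(N,1)}$ for all $N\gg0$.
\item For each $\omega$ there is an $N_0$ such that, for $N\geq N_0$, every open substack meeting $Z_{\omega(N,1)}$ contains a point with an iterated filtration of type $\omega$.
\end{enumerate}
\end{lem}

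\begin{proof}
Let $w\colon B\bG_m^2\to\cX$ be a point of $\omega$. We apply the local structure theorem \cite[Theorem 1.1]{AHR} to the image of $\bG_m^2$ in the stabilizer. It gives an affine $\bG_m^2$-scheme $Y$, a fixed point $y$ and a smooth morphism $[Y/\bG_m^2]\to\cX$ that restricts to $w$ at $y$. Choose homogeneous generators of $\cO(Y)$. Choose $N_0$ such that for $N\geq N_0$ and every weight $(a,b)$ of a generator, $Na+b$ has the sign of the first non-zero entry of $(a,b)$. Evaluating the generators shows that for $y'\in Y$ and $N\geq N_0$
\begin{equation}\label{eq:limits}
\lim_{t\to0}(t^N,t)y'=\lim_{s\to0}(1,s)\lim_{t\to0}(t,1)y',
\end{equation}
where one side exists if and only if the other does.

For (1) take $w=g|_{B\bG_m\times0}$. We lift first $g$ and then $f$ to $[Y/\bG_m^2]$. In both cases a lift is given at the closed point. It extends to all infinitesimal neighborhoods, because these are cohomologically affine and the chart is smooth. The formal lift is algebraic by coherent completeness and Tannaka duality \cite[Theorem 1.3 and Section 2]{AHR}. So $x$ is the image of a point $y'$ for which the right side of \eqref{eq:limits} equals $y$. The left side is the required filtration.

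For (2) let $F$ be the component of $Y^{\bG_m^2}$ containing $y$, and let $F^+$ be the set of $y'$ for which the limit \eqref{eq:limits} exists and lies in $F$. The images of these points have iterated filtrations of type $\omega$. The stack $[F^+/\bG_m^2]$ is a component of $\Filt([Y/\bG_m^2])$. Its morphism to the irreducible stack $\Filt_{\omega(N,1)}$ is smooth and hence dominant. This proves (2).
\end{proof}

\section{Proper moduli spaces defined by stability data}

In this section $k=\bC$ and $\cX$ is smooth and connected. We first show that a single cohomology class decides whether a separated good moduli space is proper. This needs no further assumption on $\cX$.

\subsection{The class of a general point}
Suppose first that $\cX$ is of finite type. It has a dense open substack that is a gerbe over a smooth variety $Q$. Put $c=\dim Q$. For $q\in Q(\bC)$ let $\cY_q\subseteq\cX$ be the closure of the fiber of the gerbe. It is integral of codimension $c$. Let $\cY\subseteq\cX\times Q$ be the closure of the graph of the map from the gerbe to $Q$. After shrinking $Q$, the stack $\cY$ is flat over $Q$ with fibers $\cY_q$. Thus
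$$\gamma:=[\cY_q]\in H^{2c}(\cX)$$
does not depend on $q$. It is compatible with restriction to non-empty open substacks. In general $H_{2c}(\cX)$ is the colimit of the homology groups of the quasi-compact open substacks, so their classes define a class $\gamma\in H^{2c}(\cX)$.

\begin{prop}\label{prop:proper}
Let $\cU\subseteq\cX$ be a non-empty quasi-compact open substack with a separated good moduli space $p\colon\cU\to M$.
\begin{enumerate}
\item If $M$ is proper, then $\gamma|_\cU\neq0$.
\item If $M$ is not proper and $\cX'\supseteq\cU$ is open and quasi-compact, then $\gamma|_{\cX'}$ is a linear combination of classes of integral closed substacks of $\cX'$ disjoint from $\cU$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that the gerbe lies in $\cU$. Then $\bC(Q)$ is the field of rational functions on $\cU$, and $p$ induces a dominant morphism $Q\to M$.

(1) As $\cU$ is smooth, there is an effective Cartier divisor that bounds the poles of a finite set of generators of $\bC(Q)$. Let $\cL$ be its line bundle. Let $\cU'\subseteq\cU$ be the open substack on which some local section of some $p_*\cL^n$ with $n>0$ does not vanish. It has the good moduli space
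$$p'\colon\cU'\to M':=\Proj_M\bigoplus_{n\geq0}p_*\cL^n$$
(see \cite[Section 13]{Alp}). The space $M'$ is integral and proper. By the choice of $\cL$ its function field is $\bC(Q)$. The morphism $p'$ is smooth over a dense open subset of $M'$. For dimension reasons every component of a general fiber meets the gerbe. Hence a general fiber is $\cY_q\cap\cU'$, and $\gamma|_{\cU'}=p'^*[m]$ for the class $[m]\in H^{2c}(M')$ of a smooth point.

By \cite[Theorem 5.1]{Kin} the direct image of the constant sheaf from a smooth stack with affine diagonal to its good moduli space is pure. So $Rp'_*\bQ$ is a sum of shifted intersection complexes. As $p'_*\bQ=\bQ$, there is a projection $Rp'_*\bQ\to\mathrm{IC}_{M'}[-c]$ whose composition with $\bQ\to Rp'_*\bQ$ is an isomorphism on a dense open subset. This composition sends $[m]$ to a non-zero multiple of the class of a point in $I\!H^{2c}(M')$. That class is non-zero because $M'$ is proper. Therefore $p'^*[m]\neq0$.

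(2) Choose a compactification $M\subsetneq\overline M$ in which $M$ is dense. After shrinking $Q$ there is a projective compactification $\overline Q$ that maps onto $\overline M$. Take an irreducible curve in $\overline Q$ that meets both $Q$ and the preimage of $\overline M\sm M$. Let $\overline B$ be its normalization, $B\subseteq\overline B$ the preimage of $Q$, $g\colon\overline B\to\overline M$ the induced map and $b_\infty$ a point with $g(b_\infty)\notin M$.

Form the family $\cY$ for $\cX'$, and let $\overline\cY$ be the closure of $\cY\times_QB$ in $\cX'\times\overline B$. It is flat over $\overline B$, so its fiber over $b_\infty$ has class $\gamma|_{\cX'}$. The closed substack $\{(u,b)\mid p(u)=g(b)\}$ of $\cU\times\overline B$ contains a dense subset of $\overline\cY$. It therefore contains $\overline\cY\cap(\cU\times\overline B)$. Hence the fiber over $b_\infty$ is disjoint from $\cU$.
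\end{proof}

\subsection{Existence of the moduli space}

\begin{thm}\label{thm:exist}
Let $\cX$ be $S$-complete and $\Theta$-reductive, let $D\subseteq\Lambda$ and put $\cU=\cX^{ss}(D)$.
\begin{enumerate}
\item If $\cX$ is of finite type, then $\cU$ is open.
\item If $\cU$ is open and quasi-compact and $D$ satisfies {\rm(S)}, then $\cU$ has a separated good moduli space.
\item If in addition $D$ satisfies {\rm(P)}, then this space is non-empty and proper.
\end{enumerate}
\end{thm}

\begin{proof}
\step{Step 1: Openness.} If $\cX$ is of finite type, it has a good moduli space. \'Etale locally on this space $\cX$ is of the form $[Y/H]$ with $Y$ affine and $H$ reductive \cite[Theorem 4.12]{AHR}. The formation of $\Filt$ commutes with this base change, because maps from $\Theta$ to algebraic spaces are constant. The image of a component of $\Filt([Y/H])$ is given by $H\cdot F^+$, where $F^+$ is a component of the closed set of points that have a limit under a cocharacter. This image is closed since $F^+$ is stable under a parabolic subgroup. Embedding $Y$ in a representation shows that only finitely many such images occur. So any union of them is closed, which proves (1).

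\step{Step 2: Graded points.} Let $f$ be a filtration of type $\alpha$ of a point $x\in\cU$, defined over an algebraically closed field, and suppose $-\alpha\notin D$. We claim that $\gr f\in\cU$.

Otherwise there is a $\beta\in D$ such that the fiber $F$ of $\Filt_\beta\to\cX$ over $\gr f$ is non-empty. This fiber is a separated algebraic space, and the grading defines an action of $\bG_m$ on it. As $\cX$ is $\Theta$-reductive, $F$ satisfies the valuative criterion for properness. So an orbit map $\bG_m\to F$ extends to $\bA^1$, and the image of $0$ is a fixed point. This fixed point is a morphism $g\colon B\bG_m\times\Theta\to\cX$, and $(f,g)$ is an iterated filtration of $x$. Its type satisfies $\omega(1,0)=\alpha$ and $\omega(0,1)=\beta$. We have $\alpha\notin D$ because $x\in\cU$. By (S) and Lemma \ref{lem:perturb} (1), for large $N$ the point $x$ has a filtration of type $\omega(N,1)\in D$. This is a contradiction.

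\step{Step 3: The valuative criteria.} A morphism $\oST_R\sm0\to\cU$ extends to $\oST_R\to\cX$. The two axes of the special fiber are filtrations of opposite types of points of $\cU$. Neither type lies in $D$, so $0$ maps to $\cU$ by Step 2.

A morphism $\Theta_R\sm0\to\cU$ extends to $\Theta_R\to\cX$, which is a family of filtrations of some type $\alpha$. The generic graded point lies in $\cU$ and has a filtration of type $-\alpha$, so $-\alpha\notin D$. Step 2 applied to the special fiber shows that $0$ maps to $\cU$. Now (2) follows from Theorem \ref{thm:AHLH}.

\step{Step 4: Properness.} Let $\mu$ be as in (P). As $\mu\neq0$, no $Z_\alpha$ with $\alpha\in D$ is dense. So $\cU$ contains the generic point of $\cX$. Choose a quasi-compact open $\cX'\supseteq\cU$ such that $\mu$ comes from $\cX'$. If the moduli space is not proper, write $\gamma|_{\cX'}=\sum m_j[\cY_j]$ as in Proposition \ref{prop:proper} (2). The generic point of $\cY_j$ lies in $Z_\alpha$ for some $\alpha\in D$. The class of the closure of $\cY_j$ in $\cX$ then vanishes on $\cX\sm\overline Z_\alpha$, so it pairs to zero with $\mu$. Hence $\lr{\gamma,\mu}=0$, contradicting (P).
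\end{proof}

\section{Free chains of filtrations}

This section contains the key technical result, Proposition \ref{prop:transport}, which relates the types occurring in a chain to its two ends. The field $k$ is again arbitrary and $\cX$ is smooth. Its tangent complex $\bT_\cX$ is perfect of amplitude $[-1,0]$.

\subsection{Chains and their smoothings}
Fix $n\geq1$ and let $\bA^n=\Spec k[t_1,\dots,t_n]$. For $1\le i\le n$ put
$$\cW_i:=[\Spec k[t_1,\dots,t_n,x_i,y_i]/(x_iy_i-t_i)\,/\,\bG_m],$$
where $x_i$ and $y_i$ have weights $1$ and $-1$. The open substacks $\{x_i\neq0\}$ and $\{y_i\neq0\}$ are both isomorphic to $\bA^n$. Let $\cW\to\bA^n$ be the flat family obtained by gluing $\{y_i\neq0\}\subseteq\cW_i$ to $\{x_{i+1}\neq0\}\subseteq\cW_{i+1}$ for all $i<n$. We call the sections $\{x_1\neq0\}$ and $\{y_n\neq0\}$ its \emph{ends}. Where $t_j\neq0$ for all $j\neq i$, we have $\cW=\cW_i$, and the ends are $\{x_i\neq0\}$ and $\{y_i\neq0\}$.

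The fiber of $\cW$ over $0$ is $\cC=[C/\bG_m]$, where $C$ is a curve with $n$ nodes. It consists of two affine lines joined by a chain of $n-1$ projective lines.

\begin{defn}
A \emph{chain} of length $n$ in $\cX$ is a morphism $\varphi\colon\cC\to\cX$. Let $\cI\subseteq\cO_\cC$ be the ideal of the $x_1$-axis. The chain is \emph{free} if
$$H^1(\cC,\varphi^*\bT_\cX\otimes\cI)=0.$$
\end{defn}

A chain has $n+1$ open points, with images $z_0,\dots,z_n\in\cX(k)$. The $x_i$-axis is a filtration of $z_{i-1}$, whose type we denote by $\alpha_i$. The $y_i$-axis is a filtration of $z_i$ of type $-\alpha_i$. Both have the $i$-th node as their graded point. Every chain of length one is free, because $\cC$ is then cohomologically affine.

Let $\cM\to\bA^n$ be the stack of morphisms from the fibers of $\cW$ to $\cX$. It is an iterated fiber product of the corresponding stacks for the $\cW_i$. These are algebraic and locally of finite type by \cite[Theorem 5.10]{AHR}, because $\cW_i\to\bA^n$ is a flat good moduli space. So the same holds for $\cM$. Let $\cM_0$ be its fiber over $0$.

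\begin{lem}\label{lem:smooth}
At a free chain $\varphi$, both $\cM\to\bA^n$ and the restriction $\cM_0\to\Filt(\cX)$ to the $x_1$-axis are smooth.
\end{lem}

\begin{proof}
As the $x_1$-axis $\Theta$ is cohomologically affine, $H^1(\Theta,\varphi^*\bT_\cX)=0$. The sequence $0\to\cI\to\cO_\cC\to\cO_\Theta\to0$ then shows that $H^1(\cC,\varphi^*\bT_\cX)=0$ and that $H^0(\cC,\varphi^*\bT_\cX)\to H^0(\Theta,\varphi^*\bT_\cX)$ is surjective. The first group contains the obstructions to deforming $\varphi$ along the flat family $\cW$. So $\cM\to\bA^n$ is smooth at $\varphi$, and hence so is $\cM_0$. The second map is the differential of $\cM_0\to\Filt(\cX)$.
\end{proof}

\begin{prop}\label{prop:transport}
Let $\varphi$ be a free chain and $\cU\subseteq\cX$ any open substack.
\begin{enumerate}
\item If $z_n\in\cU$, then $-\alpha_i\notin D(\cU)$ for all $i$.
\item If $\alpha_1\notin D(\cU)$, then $\alpha_i\notin D(\cU)$ for all $i$.
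\end{enumerate}
\end{prop}

\begin{proof}
Choose a scheme $S$, a smooth morphism $S\to\cM$ and a point $s$ mapping to $\varphi$, such that $S$ is smooth over $\bA^n$. The two ends define morphisms $e_0,e_n\colon S\to\cX$. Let $S_i$ be the component of $\{t_i=0\}$ containing $s$, and let $S_0\subseteq S_i$ be the component of $\{t_1=\dots=t_n=0\}$ containing $s$. These schemes are smooth and irreducible.

The axes of $\cW_i$ define morphisms $S_i\to\Filt_{\alpha_i}$ and $S_i\to\Filt_{-\alpha_i}$. Let $S_i^\circ\subseteq S_i$ be the dense open subset where $t_j\neq0$ for all $j\neq i$. Over $S_i^\circ$ these are filtrations of $e_0$ and of $e_n$ respectively.

In case (1) the open set $e_n^{-1}(\cU)$ contains $s$, so it meets $S_i^\circ$. This gives a point of $\cU$ with a filtration of type $-\alpha_i$. In case (2) the morphism $S_0\to\Filt_{\alpha_1}$ is dominant by Lemma \ref{lem:smooth}. So $e_0^{-1}(\cU)$ meets $S_0$, and therefore it meets $S_i^\circ$. This gives a point of $\cU$ with a filtration of type $\alpha_i$.
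\end{proof}

We call a type $\alpha$ \emph{neutral} for $\cU$ if neither $\alpha$ nor $-\alpha$ lies in $D(\cU)$.

\begin{lem}\label{lem:neutral}
Let $\cU\subseteq\cX$ be an open substack that is $S$-complete and $\Theta$-reductive, and let $f$ be a filtration of $x\in\cX(k)$ of neutral type $\alpha$. Then $x\in\cU$ if and only if $\gr f\in\cU$.
\end{lem}

\begin{proof}
If $\gr f\in\cU$, then $x\in\cU$ since $\cU$ is open. For the converse we first find one graded point of type $\alpha$ in $\cU$. Consider the chain $\cC\to B\bG_m\to\cX$ of length one defined by $\gr f$, and choose $S\supseteq S_0$ as in the previous proof. Lemma \ref{lem:smooth} applies to both axes, so $S_0$ dominates both $\Filt_\alpha$ and $\Filt_{-\alpha}$. As $\alpha$ is neutral, a general point of $S_0$ is a chain with both ends in $\cU$. Put $R=k[[\pi]]$. Since $S\to\bA^1$ is smooth, there is an $R$-point of $S$ through this chain with $t_1=\pi$. It is a morphism $\oST_R\to\cX$ that sends $\oST_R\sm0$ to $\cU$. By $S$-completeness of $\cU$ and uniqueness of extensions, it sends $0$ to $\cU$.

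Thus the filtrations whose graded point lies in $\cU$ form a dense open substack of $\Filt_\alpha$. Choose an $R$-point of $\Filt_\alpha$ with special point $f$ and generic point in this substack. If $x\in\cU$, it is a morphism $\Theta_R\to\cX$ that sends $\Theta_R\sm0$ to $\cU$. By $\Theta$-reductivity $\gr f\in\cU$.
\end{proof}

\subsection{Existence of free chains}

\begin{defn}
A smooth stack $\cX$ is \emph{freely linked} if the following holds over every algebraically closed extension $k'$ of $k$. If two $k'[[\pi]]$-points of $\cX$ have isomorphic generic fibers, then their special fibers are the ends $z_0$ and $z_n$ of a free chain.
\end{defn}

Put $R=k[[\pi]]$ and $K=k((\pi))$. The next lemma is a version of \cite[Lemma 2.1]{Hei}.

\begin{lem}\label{lem:chain}
Let $Y$ be a proper $R$-scheme with an action of $\bG_m$, and let $a,a'\in Y(R)$ satisfy $a'=\pi\cdot a$ in $Y(K)$. Then for some $n$ there is an equivariant morphism $C\to Y_k$ with ends $a(0)$ and $a'(0)$.
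\end{lem}

\begin{proof}
The formulas $x\cdot a$ and $y^{-1}\cdot a'$ define an equivariant morphism to $Y$ from the complement of the origin in $\Spec R[x,y]/(xy-\pi)$. The normalization of the closure of its graph is a proper equivariant modification of this surface. By \cite[Chapter IV, \S3]{KKMS} it is the toric $R$-scheme given by a subdivision of $[0,1]$ at rational points. Let $n$ be a common denominator. Over $R'=k[[\pi^{1/n}]]$ this scheme is dominated by the one given by the subdivision into $n$ equal parts. The latter has the charts $\Spec R'[x_i,y_i]/(x_iy_i-\pi^{1/n})$, so its special fiber is $C$.
\end{proof}

\begin{prop}\label{prop:linked}
The stacks {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem \ref{thm:HM} are freely linked.
\end{prop}

\begin{proof}
All three classes are stable under extension of $k$, so we may take $k'=k$. In case (a) the two $R$-points define a morphism $\oST_R\to\cX$. Its special fiber is a chain of length one.

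For the other cases, also write $\cI$ for the ideal of the $x_1$-axis in $C$. It is $\cO_{C'}(-w)$, where $C'$ is the union of the remaining components and $w$ is the first node. As $H^1(C',\cO)=0$ and the constants surject onto the residue field of $w$, we have $H^1(C,\cI)=0$. Cohomology on $\cC$ is the invariant part of cohomology on $C$, so it suffices to prove the required vanishing on $C$.

(c) The two points lift to $a,a'\in X(R)$. By the Cartan decomposition of $G(K)$ we can choose the lifts so that $a'=\lambda(\pi)a$ for a cocharacter $\lambda$. Lemma \ref{lem:chain} gives $\psi\colon C\to X$ and hence a chain in $[X/G]$. The tangent complex pulls back to $[\mathfrak g\otimes\cO_C\to\psi^*T_X]$. So the group in question is a quotient of $H^1(C,\psi^*T_X\otimes\cI)$. This vanishes, because $\psi^*T_X\otimes\cI$ is a quotient of a sum of copies of $\cI$.

(b) Let $\Sigma$ be the curve. By \cite[Theorem 2]{DS} both bundles on $\Sigma_R$ are Zariski locally trivial. The local ring of $\Sigma_R$ at the generic point of the special fiber is a DVR with uniformizer $\pi$. By the Cartan decomposition we can trivialize the bundles over this ring in such a way that the given isomorphism becomes $\lambda(\pi)$. The trivializations extend to the complement of a relative effective divisor $H\subseteq\Sigma_R$, which we may assume to contain the marked points.

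Parabolic bundles with a trivialization outside $H$ form a flag bundle over a Beilinson--Drinfeld Grassmannian. The group $\bG_m$ acts on the trivialization through $\lambda$, and this ind-scheme is a union of invariant projective $R$-schemes. Lemma \ref{lem:chain} gives a chain in $\cX$, defined by a parabolic bundle on $\Sigma\times C$ that is trivial on $(\Sigma\sm H_k)\times C$. Let $\mathcal E$ be the vector bundle of its infinitesimal automorphisms preserving the parabolic structure. The group in question is $H^2(\Sigma\times C,\mathcal E\otimes\cI)$. For the projection $q$ to $\Sigma$ it equals $H^1(\Sigma,R^1q_*(\mathcal E\otimes\cI))$. Since $H^1(C,\cI)=0$, the sheaf $R^1q_*(\mathcal E\otimes\cI)$ is supported on the finite set $H_k$. So the group vanishes.
\end{proof}

\section{Proof of the main results for freely linked stacks}

By Proposition \ref{prop:linked}, cases (a)--(c) of Theorem \ref{thm:HM} are contained in the following statement.

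\begin{thm}\label{thm:linked}
Let $\cX$ be connected and freely linked, and let $\cU\subseteq\cX$ be a non-empty open substack with a proper good moduli space. Then every geometric point $z\notin\cU$ has a filtration of a type $\alpha$ with $\alpha\in D(\cU)$ and $-\alpha\notin D(\cU)$. In particular $\cU=\cX^{ss}(D(\cU))$.
\end{thm}

\begin{proof}
After enlarging $k$ we may assume that $z$ is a $k$-point. Since $\cU$ is dense, there is a $k[[\pi]]$-point of $\cX$ with special fiber $z$ and generic fiber in $\cU$. By Theorem \ref{thm:AHLH} (2), after a finite extension the generic fiber also extends to a $k[[\pi]]$-point of $\cU$. So there is a free chain with $z_0=z$ and $z_n\in\cU$. By Proposition \ref{prop:transport} (1) none of the types $-\alpha_i$ lies in $D(\cU)$.

Suppose $\alpha_1\notin D(\cU)$. Then all $\alpha_i$ are neutral by Proposition \ref{prop:transport} (2). By Lemma \ref{lem:neutral}, each of $z_{i-1}$ and $z_i$ lies in $\cU$ if and only if the $i$-th node does. From $z_n\in\cU$ we get $z_0\in\cU$, a contradiction. So $\alpha=\alpha_1$ has the required properties. The inclusion $\cU\subseteq\cX^{ss}(D(\cU))$ holds by definition.
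\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
One direction is Theorem \ref{thm:exist}. Conversely, let $\cU\neq\varnothing$ have a proper good moduli space and put $D=D(\cU)$. By Theorem \ref{thm:linked} we have $\cU=\cX^{ss}(D)$.

To check (S), suppose that $\omega(1,0)$ is neutral and that $\omega(N,1)\notin D$ for arbitrarily large $N$. By Lemma \ref{lem:perturb} (2) some point of $\cU$ has an iterated filtration $(f,g)$ of type $\omega$. By Lemma \ref{lem:neutral} the point $\gr f$ lies in $\cU$. It has a filtration of type $\omega(0,1)$, so $\omega(0,1)\notin D$.

To check (P), use Proposition \ref{prop:proper} (1) to choose $\mu\in H_{2c}(\cU)$ with $\lr{\gamma,\mu}=1$. For $\alpha\in D$ the open substack $\cU$ is contained in $\cX\sm\overline Z_\alpha$. So the image of $\mu$ in $H_{2c}(\cX)$ is as required.

Finally, a set $D$ is saturated if and only if it consists of all types $\alpha$ with $Z_\alpha\cap\cX^{ss}(D)=\varnothing$. Together with Theorem \ref{thm:exist} this gives the bijection for stacks of finite type.
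\end{proof}

For objects of an abelian category it is enough to test subobjects. We state this for quivers.

\begin{cor}
Let $\cU$ be a non-empty open substack of the stack of representations of dimension vector $d$ of a quiver. If $\cU$ has a proper good moduli space, then there is a set $\mathcal A$ of dimension vectors such that a representation lies in $\cU$ if and only if the dimension vectors of all its subrepresentations lie in $\mathcal A$.
\end{cor}

\begin{proof}
The stack is smooth, connected and $S$-complete \cite[Section 7]{AHLH}. Let $\mathcal A$ be the set of dimension vectors of subrepresentations of points of $\cU$. Let $E\notin\cU$. Theorem \ref{thm:linked} gives a filtration of $E$ with successive quotients of dimension vectors $e_1,\dots,e_m$ such that no point of $\cU$ has a filtration of this kind. It also gives $F\in\cU$ with a filtration $F_1\subset\dots\subset F_m=F$ whose successive quotients have dimension vectors $e_m,\dots,e_1$.

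Suppose that all sums $e_1+\dots+e_j$ lie in $\mathcal A$. Then each filtration $F_j\subset F$ has neutral type. By Lemma \ref{lem:neutral} we may replace $F$ by $F_j\oplus F/F_j$ without leaving $\cU$. Doing this for each $j$ in turn gives $\bigoplus F_j/F_{j-1}\in\cU$. This representation has a filtration with quotients $e_1,\dots,e_m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Put $\cX=[V/G]$ and $d=\dim V-\dim G$.

\step{Step 1: Construction of $\eta$.} Let $[U/G]$ be a non-empty proper Deligne--Mumford stack and put
$$P:=\{\lambda\in X_*(T)_\bR\mid V^{\lambda\geq0}\cap U\neq\varnothing\}.$$
This is a closed $W$-invariant union of faces of the rational arrangement of the hyperplanes $\chi_i=0$. We have $P\cap-P=\{0\}$. Otherwise there would be a non-zero neutral cocharacter, and by Lemma \ref{lem:neutral} it would fix a point of $U$.

If $P=\{0\}$ take $\eta=0$. Otherwise let $S$ be the unit sphere of a $W$-invariant positive definite rational quadratic form. On $S$ the function $\dist(\,\cdot\,,P\cap S)-\dist(\,\cdot\,,-P\cap S)$ is continuous, odd and $W$-invariant, and it is negative on $P\cap S$. Approximate it by a rational polynomial, average over $W$ and take the odd part. Then multiply the homogeneous components by powers of the quadratic form to make their degrees equal. We obtain a homogeneous $\eta\in A$ of odd degree that is negative on $P\sm\{0\}$.

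By construction $U\subseteq V^s(\eta)$. By Theorem \ref{thm:linked} a point outside $U$ lies in $G\cdot V^{\lambda\geq0}$ for some $\lambda\notin P$ with $-\lambda\in P$. Then $\eta(\lambda)>0$. Hence $U=V^s(\eta)$.

\step{Step 2: Separatedness.} Now let $\eta$ be arbitrary of odd degree and $U=V^s(\eta)$. Then $[U/G]=\cX^{ss}(D)$ for $D=\{\lambda\neq0\mid\eta(\lambda)\geq0\}$. As $\eta$ is odd, $0$ is the only type with $\pm\lambda\notin D$. Condition (S) holds, because $\omega(1,0)=0$ implies $\omega(N,1)=\omega(0,1)$. By Theorem \ref{thm:exist} the set $U$ is open and $[U/G]$ has a separated good moduli space. The stabilizers of closed points are reductive and have no non-trivial cocharacters, so they are finite. Thus $[U/G]$ is a separated smooth Deligne--Mumford stack. It is non-empty and proper if and only if $H^{2d}([U/G])\neq0$.

\step{Step 3: Cohomology.} We use mixed Hodge structures on the usual finite dimensional approximations of these quotient stacks. The complement $Z=V\sm U$ is the union of the images of the proper maps $G\times^{B_\lambda}V^{\lambda\geq0}\to V$ for $\lambda\in D$, and finitely many of them suffice. Here $B_\lambda\supseteq T$ is a Borel subgroup preserving $V^{\lambda\geq0}$. Up to sign the Gysin maps are given by the formula defining $I(\eta)$. The product is the Euler class of $V/V^{\lambda\geq0}$, and the antisymmetrization is integration over $G/B_\lambda$.

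The cohomology $A$ of $\cX$ is pure and $H^j_{[Z/G]}(\cX)$ has weights $\geq j$. So the restriction $H^j(\cX)\to H^j([U/G])$ has as image the part of weight $j$, and its kernel is the image of the weight $j$ part of $H^j_{[Z/G]}(\cX)$. For a proper surjection of varieties, pull-back is injective on the weight $i$ quotient of $H^i_c$. This follows by applying \cite[Proposition 8.2.5]{Del} to compactifications. By duality the kernel of the restriction is spanned by the images of the Gysin maps. It therefore equals $I(\eta)$.

So if $A/I(\eta)$ is non-zero in degree $d$, then $[U/G]$ is non-empty and proper. Conversely, in that case its cohomology is pure. It then equals $A/I(\eta)$, which is thus non-zero in degree $d$.
\end{proof}

\section{Proof of the main result for torus quotients}

We now prove case (d) of Theorem \ref{thm:HM}. Let $U\subseteq X$ be a non-empty invariant open subset with a proper good quotient $p\colon U\to M$. After enlarging $k$ it suffices to consider a point $z\in X(k)\sm U$. We assume that every Bia\l ynicki-Birula cell containing $z$, for every cocharacter, meets $U$, and we derive a contradiction. Put $N_\bR=X_*(T)_\bR$ and fix a Euclidean norm on it.

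\step{Step 1: The cells through $z$.} By \cite{Sum} we can cover $X$ by finitely many invariant affine open subsets, which we call charts. Choose homogeneous generators of their coordinate rings. The hyperplanes defined by the weights of the generators decompose $N_\bR$ into finitely many relatively open rational cones $\sigma$. All cocharacters in one cone give the same limit of $z$.

Let $\cO$ be the completed local ring of $X$ at $z$, with maximal ideal $\fm$. For $\lambda\in\sigma$ choose a chart $X_\sigma$ containing this limit, and hence $z$. Let $\fp_\lambda=\fp_\sigma\subseteq\cO$ be the ideal generated by the homogeneous $f\in\cO(X_\sigma)$ with $\lr{\wt f,\lambda}<0$. It is generated by those chosen generators that have this property. It is the ideal of the cell through $z$ for any cocharacter in $\sigma$. So it does not depend on the chart, and $\cO/\fp_\lambda$ is regular. We have $\fp_0=0$. If $\lambda\in\overline\sigma$, then $X_\sigma$ is also a chart for $\lambda$, and
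\begin{equation}\label{eq:semicont}
\fp_\lambda\subseteq\fp_\sigma.
\end{equation}

Let $\fa\subseteq\fm$ be the ideal of $X\sm U$. The cells are irreducible, so our assumption says that $\fa\not\subseteq\fp_\lambda$ for all $\lambda$. In particular $\dim\cO/\fp_\lambda>0$. Choose $\kappa$ such that for each $\lambda$ the image of $\fa$ in $\cO/\fp_\lambda$ contains an element of order at most $\kappa$.

\step{Step 2: Contractible spaces of valuations.} Consider the semivaluations $v\colon\cO\to[0,\infty]$ that are trivial on $k^*$. The value of $v$ on an ideal is its minimum on a finite set of generators. Put
$$L:=\{v\mid v(\fm)=1,\ v(\fa)\leq\kappa\},\qquad L_\lambda:=\{v\in L\mid v(\fp_\lambda)=\infty\}.$$
These are closed subsets of the compact Hausdorff space $[0,\infty]^\cO$, and $L=L_0$. We claim that every $L_\lambda$ is non-empty and contractible. We use a homotopy of the kind introduced in \cite{Ber}.

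Write $\cO/\fp_\lambda=k[[u_1,\dots,u_m]]$ and $f(u+u')=\sum_I\partial_If(u)\,u'^I$. For $v\in L_\lambda$ and $1\leq s<\infty$ put
$$v_s(f):=\min_I\big(v(\partial_If)+s|I|\big),$$
and put $v_\infty:=v$. Then $v_s$ is a semivaluation, since it is the pull-back of a Gauss extension of $v$ under the ring homomorphism $f\mapsto f(u+u')$. It depends continuously on $(v,s)$, because below any given bound only finitely many $I$ contribute. We have $v_s\leq v$ and $v_s(u_i)=\min(v(u_i),s)$, so $v_s\in L_\lambda$. Finally $v_1=\ord$. Indeed $v\geq\ord$ gives $v_1\geq\ord$, and $\partial_If$ is a unit for some $I$ with $|I|=\ord f$. The valuation $\ord$ lies in $L_\lambda$ by the choice of $\kappa$. This proves the claim.

\step{Step 3: Translates with a limit in $U$.} The space $M$ is a scheme. Indeed, a closed orbit of $U$ has an invariant affine neighborhood $U'$, which contains a saturated open neighborhood $U''$. An invariant function on $U'$ that vanishes on $U'\sm U''$ but not on the orbit defines a saturated affine neighborhood. So we can cover $M$ by finitely many affine open subsets $M_j$. Their preimages $U_j\subseteq U$ are affine.

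As $v(\fa)<\infty$, a point $v\in L$ defines a point of the Berkovich space $U^{an}$ for the trivial valuation on $k$, and $L\to U^{an}$ is continuous. Represent this point by $x_v\in U(K)$, where $K$ is a valued field with value group $\bR$ and valuation ring $\cO_K$. Let $C(v)\subseteq N_\bR$ be the set of valuations of those $t\in T(K)$ for which $tx_v$ extends to an $\cO_K$-point of $U$.

Let $L^j\subseteq L$ be the set of $v$ for which $p(x_v)$ extends to an $\cO_K$-point of $M_j$. It is the preimage of a compact subset of the Hausdorff space $M^{an}$, so it is closed. The $L^j$ cover $L$, because $M$ is proper. Let $f_1,\dots,f_l$ be homogeneous generators of $\cO(U_j)$. For $v\in L^j$ any extension of $tx_v$ in $U$ lies in $U_j$, because $M$ is separated. Therefore
$$C(v)=\{\nu\in N_\bR\mid v(f_i)+\lr{\wt f_i,\nu}\geq0\text{ for all }i\}.$$
This polyhedron is non-empty by Farkas' lemma, since every monomial of weight $0$ in the $f_i$ is a function on $M_j$ and so has non-negative valuation.

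The functions $v\mapsto v(f_i)\in(-\infty,\infty]$ are continuous on $L^j$ and hence bounded below. By Hoffman's bound \cite{Hof}, the distance from $0$ to $C(v)$ is at most a constant, depending only on the weights, times $\max_i(0,-v(f_i))$. So there is a $\rho$ such that every $C(v)$ contains a point of norm at most $\rho$. We conclude that
$$E:=\{(v,\nu)\in L\times N_\bR\mid\nu\in C(v),\ |\nu|\leq\rho\}$$
is compact, and that the fibers of $E\to L$ are non-empty and convex.

We claim that
\begin{equation}\label{eq:ray}
C(v)\cap\bR_{\geq0}\lambda=\varnothing\qquad\text{for }v\in L_\lambda.
\end{equation}
Let $t\in T(K)$ have valuation in $\bR_{\geq0}\lambda$, and let $f$ be a homogeneous function on the chart $X_\sigma$ for $\lambda$. If $\lr{\wt f,\lambda}<0$, then $f(tx_v)=0$. Otherwise $f(tx_v)$ has valuation at least $v(f)$. This is non-negative, and it is positive if $f(z)=0$. So $tx_v$ extends to an $\cO_K$-point of $X_\sigma$ whose special point lies in $\overline{Tz}\subseteq X\sm U$. As $X$ is separated, there is no other extension. This proves \eqref{eq:ray}. In particular $0\notin C(v)$ for all $v\in L$, and so $N_\bR\neq0$.

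\step{Step 4: The fixed point argument.} We argue as in the fixed point theorem of Eilenberg and Montgomery \cite{EM}. We use \v{C}ech cohomology and the Vietoris--Begle theorem: a continuous surjection of compact Hausdorff spaces with acyclic fibers induces an isomorphism on cohomology. By Steps 2 and 3 the preimage $E_\lambda\subseteq E$ of $L_\lambda$ is acyclic for all $\lambda$. In particular $E$ is acyclic.

Let $S\subseteq N_\bR$ be the unit sphere and
$$\Gamma:=\{(\lambda,v,\nu)\in S\times E\mid v\in L_\lambda\}.$$
By \eqref{eq:semicont} this is the union of the finitely many compact sets $(\overline\sigma\cap S)\times E_\sigma$. The projection $\mathrm{pr}\colon\Gamma\to S$ has the fibers $E_\lambda$, so it is an isomorphism on cohomology. The map
$$q\colon\Gamma\to S,\qquad(\lambda,v,\nu)\mapsto\nu/|\nu|$$
factors through $E$, so it is zero on reduced cohomology. By \eqref{eq:ray} the maps $\mathrm{pr}$ and $q$ agree nowhere. Hence $\mathrm{pr}$ is homotopic to $-q$. This is impossible, because a sphere has non-zero reduced cohomology. The proof of Theorem \ref{thm:HM} is complete.\qed

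\appendix
\section{A quotient that is not defined by types of filtrations}

In this appendix we prove Theorem \ref{thm:example}. Let $G=\PGL_2$ act by left multiplication on the space $\bP^3$ of $2\times2$ matrices, whose columns we denote by $m_1,m_2$. Let $Q=\{\det=0\}$ and $\ell=\{m_2=0\}\subseteq Q$. Let $B=\bP^2$ with the trivial action, and let $C_1,C_2\subseteq B$ be a line and a smooth conic meeting in two distinct points $b,b'$.

Let $X_1$ be the blow-up of $B\times\bP^3$ along $C_1\times\ell$. Let $H_1$, $H_2$ and $Q_1$ be the strict transforms of $C_1\times\bP^3$, $C_2\times\bP^3$ and $B\times Q$. The divisors $H_2$ and $Q_1$ are smooth and meet transversally. Let $X_2$ be the blow-up of $X_1$ along $H_2\cap Q_1$. The strict transforms $H_2'\cong H_2$ and $Q_2$ of these two divisors are disjoint.

The variety $X_2$ contains $B\times G$. Put $z=(b,1)$ and $z'=(b',1)$, and let $O\subseteq X_2$ be the closure of $Gz$. Then $O$ lies in $H_2'$ and maps into $H_1$. We will modify $X_2$ in the fiber over $b$, away from $O$.

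\step{Step 1: The filtrations of $z$ and $z'$.} Let $X\to X_2$ be a proper equivariant morphism that is an isomorphism outside a closed subset of the fiber over $b$ disjoint from $O$. We claim that $z$ and $z'$ have filtrations of the same types in $[X/G]$.

The non-trivial filtrations of these points are given by a cocharacter $\lambda(t)=\mathrm{diag}(1,t^n)$ with $n>0$ and a point $(b,g)$, respectively $(b',g)$, with $g\in G$. Consider the map $(t,s)\mapsto(s,\lambda(t)g)$ to $B\times\bP^3$. If $g_{12}\neq0$, we restrict it to $\bA^1\times C_2$. It avoids $B\times\ell$, so it lifts to $H_2\cong H_2'$. If $g_{12}=0$, we restrict it to $\bA^1\times C_1$. The ideals of $C_1\times\ell$ and of $B\times Q$ both pull back to $(t^n)$, so the map lifts to $X_1\sm Q_1\subseteq X_2$. In both cases the lift meets the fiber over $b$ only in $O$, and so it lifts to $X$. It is a connected family of filtrations containing those of $(b,g)$ and $(b',g)$. This proves the claim.

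\step{Step 2: A principal bundle that avoids $O$.} Choose coordinates $x,y$ at $b$ with $C_1=\{y=0\}$ and $C_2=\{x=0\}$. Let $B_1$ be the blow-up of $B$ in $b$, and let $e$ be a local equation of the exceptional curve $E$. Let $\cK\subseteq\cO_{B_1}^2$ be the subsheaf that agrees with $\cO^2$ away from $E$ and has the local basis $(1,x),(0,e^3)$ near $E$. Let $\overline P\to B_1$ be the $\bP^3$-bundle of matrices with rows in $\cK$. Let $P\subseteq\overline P$ be the principal $G$-bundle on which the rows form a basis of $\cK$. Away from $b$ it is $(B\sm b)\times G$. Near $E$ the natural morphism $P\to B\times\bP^3$ sends a matrix with columns $g_1,g_2$ to
$$(m_1,m_2)=(g_1,\ xg_1+e^3g_2).$$

Since $(x,y)=(e)$ and $g_1\neq0$, the ideal of $C_1\times\ell$ pulls back to $(e)$. So $P$ maps to $X_1$, and the ideals of $H_2$ and $Q_1$ pull back to $(x)$ and $(e^2)$. Let $b_1\in E$ be the zero of $x/e$. Over $E\sm b_1$ we have $(x,e^2)=(e)$. There the map lifts to $X_2$ and the ideal of $Q_2$ pulls back to $(e)$, so $P|_{E\sm b_1}$ maps into $Q_2$. Over $b_1$ the function $y$ generates $(e)$ and $m_2/y$ vanishes. So $P_{b_1}$ maps into the curve $\ell'\subseteq X_1$ in which the strict transform of $B\times\ell$ meets the fiber over $b$. This curve is disjoint from $H_1$.

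Let $B_2$ be the blow-up of $B_1$ in $b_1$, and replace $P$ and $\overline P$ by their pull-backs to $B_2$. The ideal $(x,e^2)$ becomes invertible, so we obtain an equivariant morphism $P\to X_2$. Let $F\subseteq X_2$ be the union of the fiber of $Q_2$ over $b$ and the preimage of $\ell'$. It is a closed invariant subset of the fiber over $b$ and is disjoint from $O$. It contains the image of the part of $P$ lying over $b$.

\step{Step 3: Construction of $X$.} Let $X'$ be the normalization of the closure of the graph of $P\to X_2$ in $\overline P\times X_2$. It contains $P$ as an open subset. The morphism $X'\to X_2$ is projective and is an isomorphism away from the fiber over $b$. As $X_2$ is smooth, the negative of some effective exceptional Cartier divisor is relatively ample. This divisor is invariant, because $G$ is connected. So $X'$ is the blow-up of an invariant ideal $\cI$ whose zero set lies over $b$.

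The ideal $\cI_F$ of $F$ vanishes on the part of $P$ over $b$. Hence $\cI_F^m\cO_P\subseteq\cI\cO_P$ for large $m$. Put $\cJ=\cI+\cI_F^m$, and let $X''$ be the blow-up of $X_2$ in $\cJ$. It is isomorphic to $X_2$ outside $F$. As $\cJ\cO_P=\cI\cO_P$ is invertible, $P$ maps to the open subset of $X''$ on which $\cI$ generates $\cJ\cO_{X''}$. This subset maps to $X'$, and the composition $P\to X'$ is the given open immersion. So $P\to X''$ is a dominant immersion of varieties, hence an open immersion.

Let $X\to X''$ be an equivariant projective resolution that is an isomorphism over the smooth locus, and put $U=P\subseteq X$. Then $U/G=B_2$ and $z'\in U$. We have $z\notin U$, because $z$ lies over $b$ but not in $F$. By Step 1 the points $z$ and $z'$ have filtrations of the same types.\qed

\end{document}
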